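# Growth of mutation loops via tropical pairings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the mutation loops of an arbitrary skew-symmetrizable matrix by the degree growth of their iterates. A loop has finite order, or polynomial growth, or growth $m^d\lambda^m$, where $\lambda$ is a computable algebraic unit subject to the same restriction on conjugates as a pseudo-Anosov stretch factor. If the matrix has a reddening sequence, a loop has zero entropy if and only if its cluster variables satisfy a linear recurrence. As applications, we prove conjectures of Galashin–Pylyavskyy and of Fordy–Hone.

## 1. Introduction

Felikson, Shapiro and Tumarkin [FST1, FST2] classified the exchange matrices with finite mutation class. Apart from rank two and finitely many exceptional classes, all of them come from triangulated surfaces and orbifolds [FST3]. For a surface, a sequence of mutations returning to the initial matrix is essentially a mapping class, and its iterates are described by Nielsen–Thurston theory [T1]. Intersection numbers stay bounded, grow linearly, or grow exponentially. In the last case the stretch factor $\lambda$ is an algebraic unit whose conjugates lie in the annulus $\lambda^{-1}\le|z|\le\lambda$ [Fr].

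By the classification, no surface is available for any other matrix. We show that a description of this kind nevertheless holds for every exchange matrix.

A *mutation loop* $\varphi$ of $B$ is a sequence of mutations, followed by a relabelling, which takes $B$ to itself. It acts on cluster variables by a birational map $\varphi_x$, on $Y$-variables by a birational map $\varphi_y$, and on tropical points by a piecewise linear map $\Phi$ of $\mathbb R^n$ (see Section 2). The *dynamical degree* of a birational map $\psi$ is $\lambda(\psi)=\lim(\deg\psi^m)^{1/m}$, and $\log\lambda(\psi)$ is its *algebraic entropy*.

**Theorem 5.1.** *Let $\varphi$ be a mutation loop of a skew-symmetrizable $n\times n$ matrix $B$. Exactly one of the following holds.*

1. *$\varphi$ has finite order.*
2. *$\deg\varphi_y^m$ is unbounded and is $O(m^{3n})$, and $\Phi$ fixes a nonzero integer point.*
3. *$\deg\varphi_y^m\asymp m^d\lambda^m$ with $d\in\mathbb Z_{\ge0}$ and $\lambda>1$. The number $\lambda$ is an algebraic unit of degree at most $n$, its conjugates lie in $\lambda^{-1}\le|z|\le\lambda$, and one of $\Phi,\Phi^{-1}$ stretches a ray by $\lambda$.*

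*In all cases $\lambda(\varphi_y)$ is the maximum of $1$ and the numbers $\mu^{\pm1}$, where $\mu>0$ and $\Phi\theta=\mu\theta$ for some $\theta\neq0$. It equals $\max(\lambda(\varphi_x),\lambda(\varphi_x^{-1}))$. If $\det B\ne0$, then $\deg\varphi_x^m\asymp\deg\varphi_y^m$.*

Since $\Phi$ is linear on finitely many explicit cones, the entropy is found by a finite computation.

Bellon and Viallet [BV] conjectured that dynamical degrees are algebraic integers. This is true for birational maps of the plane [DF] and false in dimension three [BDJK]. Theorem 5.1 proves it for the maps $\varphi_y$ in all dimensions, and it excludes intermediate growth.

The closest earlier work is that of Ishibashi and Kano [IK], which continues Ishibashi's Nielsen–Thurston theory for cluster modular groups [I]. They study the entropy of loops which are *sign stable*, meaning that the tropical dynamics is eventually linear. We make no assumption on the loop.

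For matrices with a reddening sequence the analogy with surfaces is closer. This class contains the acyclic matrices and those of Grassmannians and double Bruhat cells.

**Theorem 6.1.** *Suppose that $B$ has a reddening sequence. Then $\deg\varphi_x^m\asymp\deg\varphi_y^m$, and the following are equivalent:*

- *$\varphi$ has zero entropy;*
- *the cluster variables along the iterates of $\varphi$ satisfy a monic linear recurrence whose coefficients are $\varphi$-invariant Laurent polynomials;*
- *$\varphi$ has finite order, or $\deg\varphi_x^m\asymp m$.*

Such recurrences were known for particular families, including affine quivers [ARS, KS] and the examples in [FH, GP2].

In Section 7 we deduce two conjectures of Galashin and Pylyavskyy on bipartite $T$-systems. A subadditive labeling implies linear recurrences [GP2], and a weakly subadditive labeling implies zero entropy [GP3]. We also prove the criterion for zero entropy of Somos-type recurrences conjectured by Fordy and Hone [FH].

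The method rests on two tools. The first is Cao's $F$-invariant [C], a combinatorial form of the $E$-invariant of [DWZ], which we use in place of the intersection number. It forces a tropical coordinate to be small whenever it changes sign along an orbit. As a result, the orbit satisfies one fixed linear recurrence up to a bounded error, whether or not its signs stabilize. The second tool, needed for Theorem 6.1, is the family of theta functions of [GHKK].

*Remark.* We do not claim that the exponent $3n$ is sharp. For singular $B$ without a reddening sequence, we do not prove that $\lambda(\varphi_x)=\lambda(\varphi_x^{-1})$ in general.

Section 2 contains the definitions and the known facts we need. Section 3 introduces the pairing, and Section 4 derives the approximate recurrence. Theorems 5.1 and 6.1 are proved in Sections 5 and 6, and Section 7 contains the applications.

## 2. Cluster algebras, mutations, and loops

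We write $[a]_+=\max(a,0)$, $\mathbf 1=(1,\dots,1)$, and $\|\cdot\|$ for the maximum norm. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to constant factors independent of $m$.

Let $S=\operatorname{diag}(s_i)$ be such that $SB$ is skew-symmetric. We take the $s_i$ to be positive integers, coprime on each connected component, so that $S$ is determined by $B$.

A *seed* $t$ is obtained from the initial seed $t_0$ by mutations and relabellings. It carries a matrix $B_t$, a cluster $(x_{i;t})$ and $Y$-variables $(y_{i;t})$. Mutation in direction $k$ acts by

$$x_kx_k'=\prod_jx_j^{[b_{jk}]_+}+\prod_jx_j^{[-b_{jk}]_+},\qquad y_k'=y_k^{-1},\qquad y_j'=y_jy_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}. \tag{2.1}$$

Put $\hat y^\nu=x^{B\nu}$. By [FZ], there are $g$-vectors, $c$-vectors and $F$-polynomials such that

$$x_{j;t}=x^{g_{j;t}}F_{j;t}(\hat y),\qquad y_{k;t}=y^{c_{k;t}}\prod_jF_{j;t}(y)^{b_{jk;t}}, \tag{2.2}$$

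and, for $t'=\mu_kt$,

$$F_{k;t}F_{k;t'}=(1+y_{k;t})\,y^{[-c_{k;t}]_+}\prod_jF_{j;t}^{[-b_{jk;t}]_+}. \tag{2.3}$$

We use the following facts.

- **(F1)** $F$-polynomials have constant term $1$ and nonnegative coefficients. Each $c$-vector is nonnegative or nonpositive. A cluster monomial is determined by its $g$-vector, and a seed is determined by its $g$-vectors [GHKK].
- **(F2)** The $F$-polynomials of distinct non-initial cluster variables are distinct and irreducible [CKQ].
- **(F3)** The denominator vector of a non-initial cluster variable is nonnegative [CL].

A *tropical point* [FG] is a family $\xi=(\xi^t)$ of vectors in $\mathbb R^n$, permuted under relabellings, which changes under mutation by

$$\xi_k'=-\xi_k,\qquad \xi_j'=\xi_j+[b_{jk}]_+[\xi_k]_+-[-b_{jk}]_+[-\xi_k]_+ . \tag{2.4}$$

We identify $\xi$ with $\xi^{t_0}$. Let $\xi_\pm$ be the points $\pm\mathbf 1$. Note that $(\xi^t)$ is a tropical point for $B$ if and only if $(-\xi^t)$ is one for $-B$.

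For a polynomial $F$ with nonnegative coefficients and $r\in\mathbb R^n$, let $F[r]$ be the maximum of $\nu\cdot r$ over the exponents $\nu$ of $F$. This operation extends to subtraction-free rational functions, turning products into sums and sums into maxima. Comparing (2.1) with (2.4), we get

$$y_{k;t}[S\xi]=s_k\xi^t_k. \tag{2.5}$$

The $g$-vectors of a cluster monomial with respect to all seeds form an integer tropical point $\xi$, which we call a *cluster point*. Let $F^t_\xi$ be the $F$-polynomial of this monomial with respect to $t$. By [FZ, Section 6] and [GHKK], for $t'=\mu_kt$ we have

$$(1+y_k')^{-[\xi^t_k]_+}F_\xi^{t'}(y')=(1+y_k)^{-[-\xi^t_k]_+}F_\xi^t(y). \tag{2.6}$$

A mutation loop $\varphi$ leads from $t_0$ to a seed $t_1$ with $B_{t_1}=B$. Repeating it or its reverse gives seeds $t_m$, $m\in\mathbb Z$. The maps $\varphi_x^m$ and $\varphi_y^m$ express the variables of $t_m$ through those of $t_0$, and $\Phi^m\xi=\xi^{t_m}$. The loop has *finite order* if both birational maps do.

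The *degree* of a rational map is the largest degree of a numerator or denominator of its components, written in lowest terms. It agrees with the projective degree up to a bounded factor.

## 3. A pairing of tropical points

For cluster points $\xi,\eta$ put

$$K(\xi,\eta)=F^t_\xi[S\eta^t]+F^t_\eta[S\xi^t].$$

This is Cao's $F$-invariant, and its independence of $t$ is proved in [C]. We include the argument because it also gives the inequality we need.

**Lemma 3.1.** *The number $K(\xi,\eta)$ does not depend on $t$, and $\xi^t_k\eta^t_k\ge-K(\xi,\eta)$ for all $t$ and $k$.*

*Proof.* Put $H^t=F^t_\xi[S\eta^t]$. This is nonnegative by (F1). Evaluating (2.6) at $S\eta^t$ gives

$$H^{t'}-H^t=s_k\bigl([\xi^t_k]_+[-\eta^t_k]_+-[-\xi^t_k]_+[\eta^t_k]_+\bigr). \tag{3.1}$$

The right side is antisymmetric in $\xi,\eta$, which proves the first claim.

If $\xi^t_k<0<\eta^t_k$, then $H^t=H^{t'}+s_k|\xi^t_k\eta^t_k|\ge|\xi^t_k\eta^t_k|$. The opposite case follows by symmetry. ∎

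Fix a loop $\varphi$. Its *coordinates* are the finitely many functions $\xi\mapsto\xi_i^t$, where $t$ lies on the path from $t_0$ to $t_1$. Each mutation of the loop has a *mutated coordinate*, namely $\xi_k$ in (2.4).

Following [IK], choose a sign for each mutation of the loop, and call this choice $\varepsilon$. The points whose mutated coordinates weakly have these signs form a rational convex polyhedral cone $C_\varepsilon$. On this cone all coordinates are linear, and $\Phi$ coincides with a matrix $E_\varepsilon\in GL_n(\mathbb Z)$.

Call a set of points *coherent* if no coordinate takes both signs on it. A coherent set lies in some $C_\varepsilon$ and in an orthant. The closed convex cone it generates is again coherent.

**Lemma 3.2.** *Let $\xi$ be a cluster point or $\xi_-$. There are constants $K_0,K_1,\dots$ such that, for each coordinate, its values $a(m)$ at $\Phi^m\xi$ satisfy*

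$$a(m)\,a(m')\ge-K_{|m-m'|}\qquad(m,m'\in\mathbb Z). \tag{3.2}$$

*If $r_j\to\infty$ and $\Phi^{m_j}\xi/r_j\to\zeta$, then the whole orbit of $\zeta$ is coherent.*

*Proof.* Since $F^{t_0}_{\Phi\xi}=F^{t_1}_\xi$, the pairing $K$ is $\Phi$-invariant. For a cluster point, apply Lemma 3.1 with $K_l=K(\xi,\Phi^l\xi)$. For $\xi_-$, pass to $-B$. The last claim follows on dividing (3.2) by $r_j^2$, as $\Phi$ is continuous and positively homogeneous. ∎

## 4. Linear recurrences with bounded error

Let $\Theta$ be a composition of finitely many bijections of $\mathbb R^N$ of the form

$$v\mapsto Lv+\sum_\ell[\ell(v)]_+\,\omega_\ell,$$

with integer matrices $L$, integer linear forms $\ell$ and integer vectors $\omega_\ell$. Let $v(m)=\Theta^mv(0)$ be an integer orbit. We call it *admissible* if, for each form $\ell$, the values $a(m)$ it takes during the computation of $\Theta v(m)$ satisfy (3.2). Let $\tau$ be the shift $(\tau v)(m)=v(m+1)$.

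**Lemma 4.1.** *For an admissible orbit there is a monic integer polynomial $P$, with roots of multiplicity at most $N$, such that $P(\tau)v$ is bounded.*

*Proof.* Replacing each $[\ell]_+$ by either $0$ or $\ell$ turns $\Theta$ into one of finitely many integer matrices $E$. Let $P$ be the least common multiple of their characteristic polynomials, and put $r=\deg P$.

Fix $m$ and a form $\ell$, and consider the integers $a(m),\dots,a(m+r)$. If they weakly have the same sign, one of the two replacements is exact throughout this interval. If both signs occur, then by (3.2) each of them is at most $\max(K_0,\dots,K_r)$ in absolute value, and either replacement makes a bounded error.

So for a suitable $E$, depending on $m$,

$$v(m+l)=E^lv(m)+O(1)\qquad(0\le l\le r),$$

with an error bounded independently of $m$. Since $P(E)=0$, the lemma follows. ∎

**Lemma 4.2.** *For an admissible orbit, as $m\to+\infty$, either $\|v(m)\|\lesssim m^N$, or there are $\rho>1$ and $d\in\mathbb Z_{\ge0}$ such that*

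$$\|v(m)\|\asymp m^d\rho^m,\qquad v(m)=m^d\rho^m\bigl(w(m)+o(1)\bigr).$$

*Here $w(m)=\sum_z w_zz^m$ is a finite sum with $|z|=1$.*

*Proof.* By partial fractions, $v=\sum v_z$ over the roots $z$ of $P$, where each $(\tau-z)^Nv_z$ is bounded. If $|z|\le1$, then $v_z=O(m^N)$.

If $|z|>1$, the equation $(\tau-z)u=b$ with bounded $b$ has the bounded solution $u(m)=-\sum_{j\ge0}z^{-j-1}b(m+j)$. Hence $v_z(m)$ is a polynomial times $z^m$, plus a bounded term.

If all these polynomials vanish, the first alternative holds. Otherwise their leading terms give the asymptotic formula with $w\ne0$.

By the Vandermonde determinant, the maximum of $\|w\|$ over any $\deg P$ consecutive integers is bounded away from zero. Also $\|\Theta v\|\asymp\|v\|$, since $\Theta$ is a continuous positively homogeneous bijection. These two facts give the lower bound on $\|v(m)\|$. ∎

## 5. Classification of mutation loops

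In this section we prove Theorem 5.1. For a seed $t$ put

$$p_k=s_k(\xi_+)_k^t,\qquad q_k=s_k(\xi_-)^t_k,\qquad f_k=F_{k;t}[S\mathbf 1].$$

Evaluate (2.2) at $\pm S\mathbf 1$ and (2.3) at $S\mathbf 1$. Using (F1) and (2.5), we obtain

$$q_k=-c_{k;t}\cdot S\mathbf 1,\qquad p_k+q_k=\sum_jb_{jk;t}f_j, \tag{5.1}$$

$$f_k+f_k'=\sum_j[-b_{jk;t}]_+f_j+[p_k]_++[q_k]_+ . \tag{5.2}$$

Let $v(m)\in\mathbb Z^{3n}$ be the triple $(p,q,f)$ at $t_m$. The only nonlinear terms in its mutation rule are $[p_k]_+$ and $[q_k]_+$. By Lemma 3.2, $v(m)$ is an admissible orbit. So is $\Phi^m\xi_+$.

Put $D(m)=1+K(\xi_+,\Phi^m\xi_+)$. By the symmetry and invariance of $K$, we have $D(m)=D(-m)$.

**Lemma 5.2.** *The following hold for $m\in\mathbb Z$.*

(a) $\|v(m)\|\asymp D(m)\asymp\deg\varphi_y^m$.

(b) *The Lipschitz constant of $\Phi^m$ is $\lesssim D(m)$.*

(c) $\|\Phi^{-m}\xi_+\|\lesssim\deg\varphi_x^m\lesssim D(m)$*, and $\deg\varphi_x^m\asymp D(m)$ if $\det B\neq0$.*

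(d) $D(2m)\lesssim D(m)\bigl(\|\Phi^m\xi_+\|+\|\Phi^{-m}\xi_+\|\bigr)$.

*Proof.* The point $\Phi^{-m}\xi_+$ is the $g$-vector of the product of the variables of $t_m$. Hence $D(m)=1+\sum_jf_j$ at $t_m$, which is comparable to $1+\max_j\deg F_{j;t_m}$.

Consider a non-initial cluster variable with data $g,F$. Lemma 3.1 with $\eta=\xi_+$ gives $-g_i\le F[S\mathbf 1]$. By (F3), some exponent $\nu$ of $F$ satisfies $g_i+(B\nu)_i\le0$. Thus $\|g\|\lesssim\deg F$.

It follows that $\|\Phi^{\pm m}\xi_+\|\lesssim D(m)$. By (5.1) and (F1), the same bound holds for $q$ and for the $c$-vectors of $t_m$. This proves $\|v(m)\|\asymp D(m)$. Together with (2.2) and (2.5), it also proves (b) and both upper bounds on degrees.

By (F2), no nontrivial $F$-polynomial cancels in the formula for $y_{k;t_m}$. Each $F_{j;t_m}$ occurs in one of these formulas unless $j$ is an isolated vertex, and in that case it has degree at most $1$. This completes (a).

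By positivity, every monomial $x^{g+B\nu}$ occurs in the corresponding cluster variable. Taking $\nu=0$ gives the first inequality in (c). If $\det B\ne0$, then $\|B\nu\|\asymp\|\nu\|$, which gives the last claim of (c).

Finally, $D(2m)=1+K(\Phi^{-m}\xi_+,\Phi^m\xi_+)$ and $F[S\eta]\le\|\eta\|\,F[S\mathbf 1]$. This gives (d). ∎

Put $\lambda=\lambda(\varphi_y)=\lim D(m)^{1/m}$.

**Lemma 5.3.** *Let $\Phi\theta=\mu\theta$ with $\theta\ne0$ and $\mu>0$. Then $\mu$ is an algebraic unit of degree at most $n$, and all its conjugates lie in $\lambda^{-1}\le|z|\le\lambda$.*

*Proof.* Choose $\varepsilon$ with $\theta\in C_\varepsilon$ and put $E=E_\varepsilon$. Then $\mu$ is an eigenvalue of $E\in GL_n(\mathbb Z)$.

Let $\ell$ run over the linear forms which, for the signs $\varepsilon$, give those mutated coordinates that vanish at $\theta$. The subspace

$$V=\bigcap_{\ell,\ j\in\mathbb Z}\ker(\ell\circ E^j)$$

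is rational and $E$-invariant, and it contains $\theta$. So all conjugates of $\mu$ are eigenvalues of $E|_V$.

Fix $m\in\mathbb Z$ and take a sufficiently small $\xi\in V$. Along the path from $t_0$ to $t_m$, the mutated coordinates of $\theta+\xi$ vanish where those of $\theta$ do, and have the same signs elsewhere. Hence

$$\Phi^m(\theta+\xi)=\Phi^m\theta+E^m\xi.$$

By Lemma 5.2(b), $\|E^m|_V\|\lesssim D(m)$ for all $m\in\mathbb Z$. This bounds the eigenvalues as claimed. ∎

*Proof of Theorem 5.1.* We distinguish three cases.

**Case 1:** *the forward orbit of $\xi_+$ is bounded.* Being integral, it is periodic. By (F1), some $t_m$ with $m\ne0$ is a relabelling of $t_0$. Thus $\varphi$ has finite order.

In the remaining cases $D(m)$ is unbounded, and we apply Lemma 4.2 to $v(m)$.

**Case 2:** *$D(m)$ is unbounded and $D(m)\lesssim m^{3n}$.* Let $\zeta$ be a limit of $\Phi^{m_j}\xi_+/\|\Phi^{m_j}\xi_+\|$, where the norms tend to infinity. By Lemma 3.2 the orbit of $\zeta$ is coherent.

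The closed convex cone generated by this orbit contains no line, is $\Phi$-invariant, and lies in some $C_\varepsilon$. By Brouwer's theorem it contains an invariant ray. By Lemma 5.3 the eigenvalue of this ray is $1$. The fixed points of $\Phi$ in $C_\varepsilon$ form a rational polyhedral cone, so there is a nonzero integer fixed point.

**Case 3:** *$D(m)\asymp m^d\lambda^m$ with $\lambda>1$.* By Lemma 5.2,

$$\lambda^m\lesssim\|\Phi^m\xi_+\|+\|\Phi^{-m}\xi_+\|\lesssim m^d\lambda^m. \tag{5.3}$$

Replacing $\varphi$ by $\varphi^{-1}$ if necessary, we may assume that Lemma 4.2 applies to $\Phi^m\xi_+$ with $\rho=\lambda$, some exponent $d'$, and some function $w$.

Choose $m_j\to\infty$ such that $z^{m_j}\to1$ for every $z$ occurring in $w$. Then for each $m\in\mathbb Z$,

$$\frac{\Phi^{m_j+m}\xi_+}{m_j^{d'}\lambda^{m_j}}\longrightarrow\lambda^mw(m).$$

Hence $\Phi w(m)=\lambda w(m+1)$, and the norms $\|w(m)\|$ are bounded away from zero. By Lemma 3.2 the points $w(m)$ form a coherent set, so they lie in one orthant and in one cone $C_\varepsilon$. Their mean

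$$\theta=\lim_{M\to\infty}\frac1M\sum_{m=0}^{M-1}w(m)$$

is therefore nonzero and satisfies $\Phi\theta=\lambda\theta$. Lemma 5.3 gives the arithmetic properties of $\lambda$.

The formula for $\lambda(\varphi_y)$ follows from Lemma 5.3 and Case 3. The statements on $\varphi_x$ follow from Lemma 5.2(c) and (5.3). ∎

## 6. Loops of matrices with a reddening sequence

A *reddening sequence* is a sequence of mutations ending at a seed whose $c$-vectors are all nonpositive. Its existence is preserved by mutation [M], and by passing to $-B$ (reverse the sequence). In this section we assume that one exists, and we prove Theorem 6.1.

### 6.1. Theta functions

Let $\xi$ be any integer tropical point. In the scattering diagram of a seed $t$ with principal coefficients, consider the broken lines with initial exponent $\xi^t$. Those ending in the positive chamber define a series $F^t_\xi(y)$, and those ending in the negative chamber define a series $\bar F^t_\xi(y)$. We use the following results of [GHKK, Theorems 1.13 and 4.9, Propositions 0.14, 3.6 and 6.4].

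- **(T1)** $F^t_\xi$ is a polynomial with constant term $1$ and nonnegative integer coefficients. It satisfies (2.6), and for cluster points it is the polynomial of Section 2.
- **(T2)** In each seed, $F_\xi F_\eta=\sum_{\nu\ge0}\alpha_\nu\, y^\nu F_{\xi+\eta+B\nu}$ with $\alpha_\nu\in\mathbb Z_{\ge0}$ and $\alpha_0=1$. The same identity, with the same $\alpha_\nu$, holds for $\bar F$.

Two further properties follow directly from the construction.

- **(T3)** $\bar F_\xi$ is the polynomial $F_{-\xi}$ for the matrix $-B$. Indeed, negation carries one scattering diagram to the other.
- **(T4)** If $\nu$ is an exponent of $F_\xi$, then $l\nu$ is an exponent of $F_{l\xi}$ for $l\ge1$. Indeed, by positivity of the wall functions, multiplying all exponents of a broken line by $l$ gives a broken line.

The Laurent polynomial $\vartheta_\xi=x^\xi F_\xi(\hat y)$ does not depend on the seed, by (2.6). Moreover,

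$$\varphi_x^*\vartheta_\xi=\vartheta_{\Phi^{-1}\xi},\qquad \vartheta_\xi\vartheta_\eta=\sum_\nu\alpha_\nu\vartheta_{\xi+\eta+B\nu}. \tag{6.1}$$

The next lemma is a variant of Thurston's observation on integer-valued norms [T2].

**Lemma 6.2.** *For $r\in\mathbb Z^n$, each of the functions $\xi\mapsto F_\xi[r]$ and $\xi\mapsto\bar F_\xi[r]$ is the maximum of finitely many integer linear forms.*

*Proof.* By (T2)–(T4), such a function $h$ is subadditive and positively homogeneous on $\mathbb Z^n$. It therefore extends to a convex Lipschitz function on $\mathbb R^n$.

Suppose that $h$ is differentiable at $\xi$, and choose lattice points $\xi_l=l\xi+O(1)$. By convexity, the integers $h(\xi_l+e_i)-h(\xi_l)$ converge to $\partial_ih(\xi)$. So the gradients of $h$ are bounded integer vectors, and there are finitely many of them. Since points of differentiability are dense, $h$ is the maximum of the corresponding linear forms. ∎

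For integer points $\xi,\eta$ define

$$\kappa(\xi,\eta)=F^t_\xi[S\eta^t]+\bar F^t_\xi[-S\eta^t].$$

**Lemma 6.3.** *The pairing $\kappa$ is independent of $t$ and $\Phi$-invariant, and $\xi^t_k\eta^t_k\ge-\kappa(\xi,\eta)$. If $\alpha_\nu\ne0$ in* (T2)*, then for every integer point $\zeta$,*

$$\kappa(\xi+\eta+B\nu,\zeta)\le\kappa(\xi,\zeta)+\kappa(\eta,\zeta).$$

*Proof.* Under mutation the first summand of $\kappa$ changes by (3.1). By (T3), the second changes by the opposite amount. Both are nonnegative, so the first claims follow as in Lemmas 3.1 and 3.2.

For the last claim put $r=S\zeta$. By positivity,

$$\nu\cdot r+F_{\xi+\eta+B\nu}[r]\le F_\xi[r]+F_\eta[r].$$

Add the corresponding inequality for $\bar F$ and $-r$. ∎

In particular, (3.2) now holds for the orbit of every integer point.

### 6.2. A cone of periodic points

Assume that $\lambda=1$. Call a coordinate of the loop *visible* if it is nonzero at some $\Phi$-periodic integer point. Choose a finite $\Phi$-invariant set $\Sigma$ of integer points such that every visible coordinate is nonzero at some point of $\Sigma$. Put

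$$\kappa_\Sigma(\xi)=\sum_{\eta\in\Sigma}\kappa(\xi,\eta),\qquad \mathcal C=\{\xi\in\mathbb R^n:\kappa_\Sigma(\xi)=0\}.$$

By Lemmas 6.2 and 6.3, $\kappa_\Sigma$ is a nonnegative, convex, piecewise linear, $\Phi$-invariant function. So $\mathcal C$ is a $\Phi$-invariant rational convex polyhedral cone. By Lemma 6.3, no visible coordinate takes both signs on $\mathcal C$.

**Proposition 6.4.** *Some power of $\Phi$ is the identity on $\mathcal C$.*

*Proof.* **Step 1: a quotient.** In $\Phi$, replace each mutation whose mutated coordinate is visible by the linear map it induces on $\mathcal C$. Call the result $\Psi$, and compute coordinates using the steps of $\Psi$. Nothing changes on $\mathcal C$.

Let $W$ be the set of points along whose entire $\Psi$-orbit all invisible coordinates vanish. Such orbits follow fixed linear maps, so $W$ is a rational subspace.

Adding an element of $W$ does not change the mutated coordinate at any nonlinear step. Hence

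$$\Psi(\xi+w)=\Psi\xi+\Psi w\qquad(w\in W).$$

Thus $\Psi$ and the invisible coordinates descend to $\mathbb R^n/W$. Let $\bar{\mathcal C}$ be the image of $\mathcal C$, a rational polyhedral cone. We will show that $\bar{\mathcal C}=0$. Suppose that it is not.

**Step 2: $\bar{\mathcal C}$ contains a nonzero rational periodic point.** Take an integer point of $\mathcal C\setminus W$ and consider its forward orbit in the quotient. If this orbit is bounded, it is periodic, and we are done.

Otherwise take a normalized limit $\bar\zeta\in\bar{\mathcal C}$ along a subsequence tending to infinity. By (3.2), no invisible coordinate takes both signs on the orbit of $\bar\zeta$.

Consider the closed convex cone generated by this orbit. On it, $\Psi$ is linear, and the invisible coordinates of all iterates are linear and weakly of constant sign. These functions have no common nonzero zero in $\mathbb R^n/W$, so the cone contains no line.

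Brouwer's theorem gives an invariant ray in the cone. A point of this ray lifts to $\mathcal C$, where orbits grow at most polynomially in both directions by Lemma 5.2(b). So the eigenvalue is $1$. The fixed points in $\bar{\mathcal C}$ with the given signs form a rational polyhedral cone, so one of them is rational and nonzero.

**Step 3: lifting.** Let $\bar\eta\ne0$ be a rational point of $\bar{\mathcal C}$ with period $l$. Its preimage $\Pi$ in $\mathcal C$ is a nonempty rational polyhedron, and $\Phi^l$ acts on $\Pi$ by an affine bijection.

On $\Pi$ the visible coordinates weakly keep their signs and the invisible ones are constant. So $\Pi$ lies in an orthant, and therefore it has vertices. Their barycenter $\eta$ is rational and fixed by $\Phi^l$.

Since $\eta\notin W$, some invisible coordinate is nonzero at an iterate of $\eta$. A multiple of that iterate is a periodic integer point, which is a contradiction.

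**Step 4: conclusion.** We have shown that $\mathcal C\subset W$, so $\mathcal C$ is coherent. Thus it lies in an orthant, and $\Phi$ acts on it by a matrix from $GL_n(\mathbb Z)$. This matrix permutes the primitive generators of the finitely many extremal rays of $\mathcal C$. ∎

### 6.3. Linear recurrences

Keep the assumption $\lambda=1$, and let $\Phi^l$ be the identity on $\mathcal C$. Put

$$c=\max_i\kappa_\Sigma(e_i),\qquad \Xi=\{\xi\in\mathbb Z^n:\kappa_\Sigma(\xi)\le c\}.$$

Let $R$ be the $\mathbb Z$-span of the $\vartheta_\eta$ with $\eta\in\mathcal C\cap\mathbb Z^n$. Let $M$ be the $\mathbb Z$-span of the $\vartheta_\xi$ with $\xi\in\Xi$.

By (6.1) and Lemma 6.3, $R$ is a ring and $M$ is an $R$-module. Both are $\varphi_x^*$-stable, and $(\varphi_x^*)^l$ is the identity on $R$. The module $M$ contains all the variables $x_{i;t_m}$.

**Lemma 6.5.** *The $R$-module $M$ is finitely generated.*

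*Proof.* By Lemma 6.2, we can subdivide $\mathbb R^n$ into finitely many rational cones on each of which both $\kappa_\Sigma$ and $\deg F_\xi=F_\xi[\mathbf 1]$ are linear. The lattice points of each cone form a finitely generated monoid. Each generator either lies in $\mathcal C$ or has $\kappa_\Sigma\ge1$.

So there is a finite set $\Xi_0\subset\Xi$ such that every $\xi\in\Xi$ can be written as $\xi_0+\eta$ with

$$\xi_0\in\Xi_0,\qquad\eta\in\mathcal C\cap\mathbb Z^n,\qquad\deg F_\xi=\deg F_{\xi_0}+\deg F_\eta .$$

By (6.1),

$$\vartheta_\xi=\vartheta_\eta\vartheta_{\xi_0}-\sum_{\nu\ne0}\alpha_\nu\vartheta_{\xi+B\nu}.$$

If $\alpha_\nu\neq0$, then $\xi+B\nu\in\Xi$ by Lemma 6.3, and $\deg F_{\xi+B\nu}\le\deg F_\xi-\nu\cdot\mathbf 1$ by (T2). Induction on $\deg F_\xi$ shows that the $\vartheta_{\xi_0}$ generate $M$. ∎

*Proof of Theorem 6.1.* By Lemma 6.2, $D(m)\lesssim\|\Phi^{-m}\xi_+\|$. Lemma 5.2 then gives $\deg\varphi_x^m\asymp D(m)\asymp\deg\varphi_y^m$.

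Suppose that $\lambda=1$. By Lemma 6.5 and the Cayley–Hamilton theorem, the $R$-linear map $(\varphi_x^*)^l$ of $M$ is annihilated by a monic polynomial over $R$. The product of the $l$ translates of this polynomial under $\varphi_x^*$ also annihilates it, and has $\varphi$-invariant coefficients. This gives the required recurrence.

Suppose next that such a recurrence holds. Then $\deg\varphi_x^m\lesssim m$. For large $m$ write

$$x_{i;t_m}=\sum_jP_{ij}(m)\,\gamma_j^m,$$

with polynomials $P_{ij}$ and distinct elements $\gamma_j$ over an algebraic closure of $\mathbb Q(x_1,\dots,x_n)$. If all the $\gamma_j$ that occur are algebraic numbers, the degrees are bounded and $\varphi$ has finite order.

Otherwise some $\gamma_j$ with $P_{ij}\ne0$ has negative value under a real valuation trivial on $\overline{\mathbb Q}$. The value of $P_{ij}(m)$ is constant for large $m$. The term $P_{ij}(m)\gamma_j^m$ is a fixed linear combination of boundedly many consecutive terms $x_{i;t_{m+r}}$. So one of these Laurent polynomials has degree $\gtrsim m$. Since $D(m+1)\asymp D(m)$, we get $\deg\varphi_x^m\asymp m$.

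The remaining implication is clear. ∎

## 7. $T$-systems and Somos-type recurrences

### 7.1. Bipartite $T$-systems

Let $A,A'$ be commuting symmetric matrices with nonnegative integer entries and disjoint supports. Assume that $A+A'$ is the adjacency matrix of a connected bipartite graph with at least two vertices, colored white and black. Define a skew-symmetric matrix $B$ by $b_{ij}=a_{ij}-a'_{ij}$ for white $j$.

Mutating all vertices of one color changes $B$ to $-B$. So mutating the white vertices and then the black ones is a loop $\varphi$. Its cluster variables satisfy

$$T_i(l+1)\,T_i(l-1)=\prod_jT_j(l)^{a_{ij}}+\prod_jT_j(l)^{a'_{ij}} .$$

The Perron vector $\pi>0$ of $A+A'$ satisfies $A\pi=\rho\pi$ and $A'\pi=\rho'\pi$. We may assume that $\rho\ge\rho'$. In the terminology of [GP2, GP3], a weakly subadditive labeling exists when $\rho\le2$, and a subadditive one exists when moreover $\rho'<2$.

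**Theorem 7.1.**

1. *If $\rho<2$, the $T$-system is periodic.*
2. *If $\rho=2>\rho'$, it satisfies a linear recurrence with invariant coefficients, and $\deg\varphi_x^m\asymp m$.*
3. *If $\rho=\rho'=2$, then $\deg\varphi_x^m\asymp m^2$.*
4. *If $\rho>2$, then $\lambda=\lambda(\varphi_x)$ satisfies $\lambda^{1/2}+\lambda^{-1/2}=\rho$.*

Part (1) is the known Zamolodchikov periodicity [K, GP1]. Positivity of the entropy in (4), and the idea of pairing with $\pi$, are from [GP3].

*Proof.* Let $\theta_i(l)$ be the mutated coordinate of a tropical point at vertex $i$ and half-step $l$. By (2.4),

$$\theta(l+1)+\theta(l-1)=A[\theta(l)]_+-A'[-\theta(l)]_+ . \tag{7.1}$$

An invariant ray with eigenvalue $\mu$ is a solution $\theta_i(l)=\mu^{l/2}v_i$ with $v\ne0$. Putting $\gamma=\mu^{1/2}+\mu^{-1/2}\ge2$, this means

$$\gamma v=A[v]_+-A'[-v]_+.$$

It follows that $\gamma[v]_+\le A[v]_+$ and $\gamma[-v]_+\le A'[-v]_+$. Pairing with $\pi$ gives $\gamma\le\rho$. If $\rho\ge2$, equality is attained at $v=\pi$.

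The maps $\varphi_x$ and $\varphi_x^{-1}$ are conjugate by a half-step. Theorem 5.1 now gives (1) and (4), and it gives zero entropy in (2) and (3).

Next we recall the standard root computation for (7.1), see [FZ, K]. Put $\beta_i(0)=e_i$ for white $i$ and $\beta_i(-1)=-e_i$ for black $i$, and define

$$\beta_i(l+1)+\beta_i(l-1)=\sum_ja'_{ij}\beta_j(l).$$

These are the roots produced by a bipartite Coxeter element of $A'$. As long as they stay positive, (7.1) gives $\theta_i(l)=\beta_i(l)\cdot\xi$ for $\xi\le0$. So they are the $c$-vectors of the mutated vertices.

If $\rho'=2$, these roots are positive for all $l\ge0$ and grow linearly. If $\rho'<2$, all components of $A'$ are Dynkin diagrams with the same Coxeter number $h$. In that case the roots are positive for $0\le l<h$ and negative for $l=h$. The same statements hold for $A$, with $\xi\ge0$ and the $c$-vectors of $-B$.

In case (2), the first $h$ half-steps therefore form a reddening sequence, and the orbit of $\xi_+$ is unbounded. Theorem 6.1 applies.

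**Upper bound in (3).** Let $u$ be the product of the variables of $t_m$. Let $F$ be its $F$-polynomial and $f$ the largest exponent of $F$. Put

$$\partial\nu=\sum_{\text{white}}\pi_i\nu_i-\sum_{\text{black}}\pi_i\nu_i.$$

The recursion gives $\partial\beta_i(l)=\pi_i>0$. The affine roots $\beta_i(l)$ lie at bounded distance from $\ker(A'-2)$. By (2.3) and induction, every exponent $\nu$ of $F$ is a sum of such roots. Hence

$$\operatorname{dist}(\nu,\ker(A'-2))\lesssim\partial\nu.$$

The $F$-polynomial of $u$ for $-B$ is $y^fF(y^{-1})$ [FZ, Section 5]. So in the same way

$$\operatorname{dist}(f-\nu,\ker(A-2))\lesssim\partial(f-\nu).$$

Both right sides are nonnegative, and their sum is $\partial f$. Using the second estimate also for $\nu=0$, we see that every $\nu$ lies within $O(\partial f)$ of both kernels. Their intersection is $\mathbb R\pi\subset\ker B$. Thus $\|B\nu\|\lesssim\partial f$.

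Now apply (5.2) with $t_m$ as the initial seed, along the path back to $t_0$. There $p,q=O(m)$ by the root computation. So the sequence $\sum_i\pi_iK(u,T_i(l))$ has second differences $O(m)$, and it starts with two zeros. Its last first difference is $\pm\partial f$, whence $\partial f=O(m^2)$.

The $g$-vectors of $t_m$ lie in one orthant by Lemma 3.1, and their sum $\Phi^{-m}\xi_+$ is $O(m)$. So (2.2) gives $\deg\varphi_x^m\lesssim m^2$.

**Lower bound in (3).** Let $\delta_i(l)$ be the largest exponent of $x_1$ in $T_i(l)$. Then

$$\delta(l+1)+\delta(l-1)=\max(A\delta(l),A'\delta(l)).$$

So the second difference of $\pi\cdot\delta(l)$ equals $\frac12\sum_i\pi_i\,|((A-A')\delta(l))_i|$.

The vectors $(A-A')\delta(l)$ are the tropicalized variables $\hat y$, so they form a nonzero integer solution of (7.1). Such a solution cannot vanish at two consecutive times. Hence $\pi\cdot\delta(l)\gtrsim l^2$ for large $l$. ∎

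Part (3) shows that the reddening hypothesis in Theorem 6.1 cannot be dropped.

### 7.2. Somos-type recurrences

Let $a_1,\dots,a_{n-1}$ be integers with $a_j=a_{n-j}$. By [FM], the recurrence

$$x_{m+n}x_m=\prod_jx_{m+j}^{[a_j]_+}+\prod_jx_{m+j}^{[-a_j]_+} \tag{7.2}$$

comes from a loop consisting of one mutation and a cyclic relabelling.

**Theorem 7.2.** *The dynamical degree of* (7.2) *is the maximum of $1$ and the positive roots of the two polynomials*

$$z^n+1-\sum_j[\pm a_j]_+z^j .$$

*The entropy is zero if and only if $\sum_j[a_j]_+\le2$ and $\sum_j[-a_j]_+\le2$. In that case the degrees grow at most polynomially.*

*Proof.* Let $\theta_m$ be the coordinate mutated at time $m$. Tropical points correspond bijectively to solutions of

$$\theta_{m+n}+\theta_m=\sum_j\bigl([a_j]_+[\theta_{m+j}]_+-[-a_j]_+[-\theta_{m+j}]_+\bigr).$$

Invariant rays are the solutions $\theta_m=\pm\mu^m$, so their eigenvalues are the positive roots of the two polynomials. These roots are symmetric under $\mu\mapsto\mu^{-1}$. Reversing the order of the variables conjugates $\varphi_x$ to its inverse. The first claim now follows from Theorem 5.1.

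Put $\mu=e^s$. By the symmetry of the $a_j$, the equation for $\mu$ becomes

$$2\cosh(ns/2)=\sum_j[\pm a_j]_+\cosh\bigl((j-n/2)s\bigr).$$

If the coefficients on the right sum to at most $2$, the left side is larger for all $s>0$. If they sum to at least $3$, the left side is smaller at $s=0$ and larger for large $s$, so there is a root $\mu>1$. The last claim follows from Theorem 5.1 and Lemma 5.2(c). ∎
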